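\documentclass[11pt,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal H^2}
\newcommand{\Le}{\mathcal L_\e}
\newcommand{\X}{\mathcal X}
\newcommand{\Jn}{J_{\mathrm{ne}}}
\newcommand{\Je}{J_{\mathrm{e}}}
\newcommand{\Co}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Jensen--Varadhan Principle in Two Dimensions]{The Jensen--Varadhan Principle for the Two-Dimensional Anisotropic KPZ Equation}
\author{Claude}
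\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the vanishing viscosity cost of an arbitrary Lipschitz profile for the nonconvex Hamilton--Jacobi equation
\[
h_t+h_xh_y=0 .
\]
The cost is finite exactly on finite-entropy solutions, where it equals the positive part of the production of Dirichlet energy. The matching recovery sequences are constructed for every such solution, with no $BV$ or other structural assumption. This gives sharp large deviation asymptotics around every Lipschitz profile for the anisotropic KPZ equation with weak noise. The proof rests on a description of the set where the viscosity inequalities fail. It also shows that the entropy production is concentrated on a rectifiable jump set, and that its positive part controls the distance to the viscosity solution.
\end{abstract}

\maketitle

\section{Introduction}

We study Lipschitz functions $h$ on $\Omega=(0,T)\times\T^2$ that satisfy
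\begin{align}\label{eq:hj}
h_t+h_xh_y=0
\end{align}
almost everywhere, but perhaps not in the viscosity sense. We write $z=(t,x,y)$, use $\nabla$ and $\Delta$ for derivatives in space and $D$ for the full gradient, and set $F(P)=P_0+P_1P_2$ for $P\in\R^3$. Thus \eqref{eq:hj} reads $F(Dh)=0$. We also let $S(h)=\max(\|h_x\|_\infty,\|h_y\|_\infty)$.

The gradient $\nabla h$ solves a system of two conservation laws in two space dimensions, which reduces to Burgers' equation if $h$ depends only on $t$ and $x+y$. All functions of $h_x$ alone, or of $h_y$ alone, are entropies of this system. Their productions are encoded by two distributions in $(z,v)\in\Omega\times\R$,
\begin{align}\label{eq:kin}
\begin{aligned}
m_1&=\partial_tW_1+\partial_x(h_yW_1)+v\,\partial_yW_1,\\
m_2&=\partial_tW_2+v\,\partial_xW_2+\partial_y(h_xW_2),
\end{aligned}
\end{align}
where $W_1=\frac12|h_x-v|$ and $W_2=\frac12|h_y-v|$. Both vanish for $|v|>S(h)$. We say that a Lipschitz a.e.\ solution is a \emph{finite-entropy solution} if $m_1$ and $m_2$ are finite signed measures. Integrating $m_1+m_2$ in $v$ gives the local production of the energy $E=\frac12\int_{\T^2}|\nabla h|^2$,
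\begin{align*}
\mu=\partial_t\frac{|\nabla h|^2}2+\partial_x\Big(\frac{h_x^2h_y}2+\frac{h_y^3}6\Big)+\partial_y\Big(\frac{h_xh_y^2}2+\frac{h_x^3}6\Big).
\end{align*}

The interest in solutions with signed entropy production goes back to Jensen and Varadhan \cite{jensen,varadhan}. They proposed that the probability for an asymmetric particle system to follow a weak solution of its hydrodynamic equation decays at a rate given by the positive part of the entropy production. They proved the upper bound on this probability. The lower bound requires one to produce a given weak solution at minimal cost, and was obtained for special solutions only. The same difficulty appears for viscous conservation laws with a control \cite{bbmn} or a weak noise \cite{mariani}, where the construction asks that the positive and negative parts of the entropy production have essentially separate supports. The upper bound was extended to scalar laws in several dimensions in \cite{bbc}. For the totally asymmetric exclusion process, Quastel and Tsai \cite{qt} used exact formulas to prove a full large deviation principle, whose rate function is the relaxation of the Jensen--Varadhan functional from a class of elementary solutions.

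The problem has motivated a fine structure theory of finite-entropy solutions of scalar laws, see \cite{dow,lo,marconi,amt}, and \cite{tww} for the eikonal equation. Our starting point is the article of Contreras Hip, Lamy and Marconi \cite{clm}, who construct generalized characteristics for such solutions of Burgers' equation. They name two goals of the theory: the large deviation principle itself, and an estimate of the distance to the entropy solution by the positive entropy production.

We address both questions for \eqref{eq:hj}. After a rotation its nonlinearity is $\frac12((\partial_1h)^2-(\partial_2h)^2)$, that of the anisotropic KPZ equation \cite{wolf}. Like the one-dimensional KPZ equation, this model has a Gaussian invariant measure with energy $E$ \cite{ces,cet}. It is the prototype of a class of two-dimensional growth processes whose hydrodynamic Hamiltonians are neither convex nor concave \cite{lt,bt}. There is no Hopf--Lax formula for general data. There is also no regularizing effect: every Lipschitz function of $x$ alone is a solution with $m_1=m_2=0$, so entropy bounds give no compactness of $\nabla h$.

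On $\X=H^1(0,T;L^2(\T^2))\cap L^2(0,T;H^2(\T^2))$ define the viscous cost
\begin{align*}
I_\e(h)=\frac1{4\e}\int_\Omega(\Le h)^2\,dz,\qquad \Le h=h_t+h_xh_y-\e\Delta h .
\end{align*}
Set $I(h)=\mu^+(\Omega)$ if $h$ is a finite-entropy solution, and $I(h)=+\infty$ otherwise. Our main result is that $I$ is the $\Gamma$-limit of $I_\e$ at every Lipschitz function.

\begin{theorem}\label{t:main}
Let $h\colon\overline\Omega\to\R$ be Lipschitz.
\begin{itemize}
\item[(i)] If $h_\e\in\X$, $h_\e\to h$ in $L^2(\Omega)$ and $\sup_\e E(h_\e(0))<\infty$, then
\[\liminf_{\e\to0}I_\e(h_\e)\geq I(h).\]
\item[(ii)] If $I(h)<\infty$, there are $h_\e\in\X$ with $h_\e(0)=h(0)$ such that $h_\e\to h$ uniformly, $S(h_\e)\to S(h)$ and $I_\e(h_\e)\to I(h)$.
\end{itemize}
\end{theorem}

In \cite{bbmn,mariani} the conserved quantity is confined to a bounded interval. In the corresponding setting we obtain full $\Gamma$-convergence.

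\begin{corollary}\label{c:gamma}
Let $S>0$ and extend $I_\e$ by $+\infty$ outside $\X$. On the metric space $\{h\in L^2(\Omega)\colon S(h)\leq S\}$, the functionals $I_\e$ $\Gamma$-converge to $I$, and sequences of bounded cost are precompact up to additive constants.
\end{corollary}

For the probabilistic statement, let $B^N$ be a standard Brownian motion in the space of real trigonometric polynomials on $\T^2$ of degree at most $N$ in each variable, with the $L^2$ scalar product. Given a Lipschitz function $h_0$, let $h^\e$ solve
\begin{align}\label{eq:spde}
dh^\e=(\e\Delta h^\e-h^\e_xh^\e_y)\,dt+\sqrt{2\e\gamma}\,dB^N,\qquad h^\e(0)=h_0 .
\end{align}

\begin{theorem}\label{t:ldp}
Let $N=N_\e$ and $\gamma=\gamma_\e>0$ satisfy $\e N/\sqrt{\log N}\to\infty$ and $\e\gamma N^4\to0$. For every Lipschitz $h$ with $h(0)=h_0$,
\begin{align*}
&\lim_{\delta\to0}\liminf_{\e\to0}\gamma\log\mathbb P\big(\|h^\e-h\|<\delta\big)\\
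&=\lim_{\delta\to0}\limsup_{\e\to0}\gamma\log\mathbb P\big(\|h^\e-h\|<\delta\big)=-I(h),
\end{align*}
where $\|\cdot\|$ may be the norm of $L^2(\Omega)$ or of $L^\infty(\Omega)$.
\end{theorem}

\begin{remark}
As far as we know, neither bound was previously available for this equation. We make no claim at profiles with unbounded gradient, so Theorem~\ref{t:ldp} is a local large deviation principle on the Lipschitz class. The noise is weak, as in \cite{mariani}. Lattice models and the equation at fixed coupling are not covered.
\end{remark}

Behind these results is a structure theorem. Let $D^+h$ and $D^-h$ be the Fr\'echet super- and subdifferentials of $h$. For $\theta>0$, the viscosity inequalities fail by at least $\theta$ on $Z_\theta=Z_\theta^\wedge\cup Z_\theta^\vee$, where
\begin{align*}
Z^\wedge_\theta&=\{z\in\Omega\colon F(P)\geq\theta\text{ for some }P\in D^+h(z)\},\\
Z^\vee_\theta&=\{z\in\Omega\colon F(P)\leq-\theta\text{ for some }P\in D^-h(z)\}.
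\end{align*}
These are Borel sets. The \emph{jump set} $J$ consists of the points $z\in\Omega$ at which
\begin{align*}
h(z+\xi)=h(z)+\min(P^+\cdot\xi,P^-\cdot\xi)+o(|\xi|),
\end{align*}
or the same with $\max$, where $F(P^\pm)=0$ and $n=P^+-P^-$ satisfies $n_1n_2\neq0$. Note that
\begin{align}\label{eq:chord}
F(sP^++(1-s)P^-)=-s(1-s)\,n_1n_2 .
\end{align}
A jump therefore violates a viscosity inequality when it is a minimum with $n_1n_2<0$ or a maximum with $n_1n_2>0$. We call $\Jn$ the set of these non-entropic jumps, and put $\Je=J\setminus\Jn$ and
\begin{align*}
e=\frac{|n_1n_2|\,(n_1^2+n_2^2)}{6\,|n|},\qquad \Co(h)=\int_{\Jn}e\,d\Ha .
\end{align*}

\begin{theorem}\label{t:structure}
A Lipschitz function $h$ is a finite-entropy solution if and only if $\Co(h)<\infty$ and
\begin{align}\label{eq:H}
\Ha(Z_\theta)<\infty\qquad\text{for all }\theta>0 .
\end{align}
In that case $J$ is countably $\Ha$-rectifiable and
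\begin{align}\label{eq:conc}
\mu=e\,\Ha\lfloor\Jn-e\,\Ha\lfloor\Je ,
\end{align}
so that $I(h)=\Co(h)$. Moreover, the viscosity solution $\bar h$ with $\bar h(0)=h(0)$ satisfies
\begin{align}\label{eq:stab}
\|h-\bar h\|_{L^\infty(\Omega)}\leq C\,I(h)^{1/12},
\end{align}
where $C$ depends only on $T$ and the Lipschitz constant of $h$.
\end{theorem}

\begin{remark}
In particular, the Lipschitz viscosity solutions are exactly the finite-entropy solutions with $\mu\leq0$. We have not tried to optimize the exponent in \eqref{eq:stab}.
\end{remark}

The proofs start from the observation that the vector field
\begin{align*}
X=\partial_t+h_y\partial_x+v\partial_y
\end{align*}
in the first equation of \eqref{eq:kin}, although merely bounded, has two Lipschitz first integrals: $h-vx$ and $y-vt$. Their level lines play the role that the curves of the Lagrangian representation have in \cite{marconi,clm}. Test functions built from them show that a violation of the viscosity inequalities at scale $r$ produces entropy of order $r^2$. This gives \eqref{eq:H}, and an argument with sliding parabolas turns \eqref{eq:H} into rectifiability.

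The recovery sequence is not obtained by approximating $h$ with simpler solutions. We place sources along finitely many pieces of surface, and switch them on by a feedback rule where the viscous solution strays from $h$. A doubling of variables \cite{cil} shows that it can then never stray far. Entropic jumps need no treatment, so it does not matter how they are interlaced with the others. Viscosity comparison arguments were applied to finite-entropy solutions of Burgers' equation by Lamy and Otto \cite{lo}, and \eqref{eq:stab} is in the spirit of their estimate.

Section~\ref{s:main} derives Theorems~\ref{t:main} and \ref{t:structure} from three propositions, which are proved in Sections~\ref{s:lower}, \ref{s:rect} and \ref{s:upper}. The estimate \eqref{eq:stab} is also proved in Section~\ref{s:upper}, and Theorem~\ref{t:ldp} in Section~\ref{s:ldp}.

\section{Proof of Theorems \ref{t:main} and \ref{t:structure}}\label{s:main}

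Throughout, $L\geq1$ is a Lipschitz constant of $h$ on $\overline\Omega$. Unless otherwise indicated, $c$ and $C$ are positive constants depending only on $L$ and $T$. For a measure $m$ on $\Omega\times\R$, we write $\pi m$ for its projection to $\Omega$.

We use three symmetries. Exchanging $x$ and $y$ exchanges the two equations in \eqref{eq:kin}. The reflection $h\mapsto-h(t,x,-y)$ changes the sign of $\Le h$ and exchanges $Z^\wedge_\theta$ with $Z^\vee_\theta$; it preserves \eqref{eq:kin}, with the same signs of $m_i$, if $v$ is replaced by $-v$ in the first equation. The time reversal $h\mapsto-h(T-t,x,y)$, $v\mapsto-v$, changes the signs of $m_i$ and exchanges $\Jn$ with $\Je$.

The first proposition allows inequalities in the definition of $W_i$. This will account for the lack of compactness of $\nabla h_\e$.

\begin{proposition}\label{p:lower}
Let $h$ be a Lipschitz a.e.\ solution of \eqref{eq:hj}. Suppose that \eqref{eq:kin} holds with finite measures $m_1,m_2$ and locally integrable functions
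\begin{align}\label{eq:major}
W_1\geq\tfrac12|h_x-v|,\qquad W_2\geq\tfrac12|h_y-v| .
\end{align}
Then \eqref{eq:H} holds and $\pi(m_1^++m_2^+)\geq e\,\Ha\lfloor\Jn$.
\end{proposition}

\begin{proposition}\label{p:rect}
Let $h$ be Lipschitz and satisfy \eqref{eq:H}. Then $Z=\bigcup_\theta Z_\theta$ is countably $\Ha$-rectifiable and $\Ha(Z\setminus\Jn)=0$. If $\Gamma$ is a $C^1$ surface, then $n$ is normal to $\Gamma$ at $\Ha$-a.e.\ point of $Z\cap\Gamma$.
\end{proposition}

\begin{proposition}\label{p:upper}
Let $h$ be Lipschitz and satisfy \eqref{eq:H} and $\Co(h)<\infty$. For each small $\theta>0$ there are $h_\e\in\X$, defined for small $\e$, with $h_\e(0)=h(0)$ and
\begin{align*}
\|h_\e-h\|_\infty\leq C\theta,\quad S(h_\e)\leq S(h)+2\theta,\quad \limsup_{\e\to0}I_\e(h_\e)\leq\Co(h)+2\theta .
\end{align*}
Moreover $\sup_t\|\Le h_\e(t)\|_{C^{1/2}(\T^2)}=O(\e^{-1/2})$ for fixed $h$ and $\theta$.
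\end{proposition}

We first record the viscous entropy balance on a time interval $(a,b)\subset(0,T)$. For $\phi\in C_c^\infty(\Omega\times\R)$ let
\begin{align*}
A_\phi(z,p)&=\frac12\int\phi(z,v)\,|p-v|\,dv,\\
K_1(u,\phi)&=-\frac12\int_{(a,b)\times\T^2}\int|u_x-v|\,(\phi_t+u_y\phi_x+v\phi_y)\,dv\,dz,
\end{align*}
and define $K_2$ symmetrically.

\begin{lemma}\label{l:visc}
Let $u\in\X$ on $(a,b)$ satisfy $I_\e(u)+E(u(a))\leq M$, and let $R=F(Du)$. Then
\begin{align}
&E(u(t))\leq E(u(a))+I_\e(u),\qquad \e^{-1}\|R\|_2^2+\e\|\nabla^2u\|_2^2\leq4M,\label{eq:energy}\\
&K_1(u,\phi)+\Big[\int_{\T^2}A_\phi(z,u_x)\Big]_a^b=-\int\big(\phi(z,u_x)\,u_{xx}+(\partial_x\partial_pA_\phi)(z,u_x)\big)R\,dz.\label{eq:balance}
\end{align}
If $\phi_1,\phi_2$ take values in $[0,1]$, then with $C=C(T,M,\phi_1,\phi_2)$,
\begin{align}\label{eq:sharp}
K_1(u,\phi_1)+K_2(u,\phi_2)+\Big[\int_{\T^2}A_{\phi_1}(z,u_x)+A_{\phi_2}(z,u_y)\Big]_a^b\leq I_\e(u)+C\sqrt\e .
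\end{align}
\end{lemma}

\begin{proof}
The space $\X$ embeds in $C_tH^1\cap L^4_tW^{1,4}$, so we may assume that $u$ is smooth. Write $(p,q)=\nabla u$. Integration by parts gives $\int_{\T^2}pq\,\Delta u=0$, hence $\frac d{dt}E(u)=-\int_{\T^2}R\,\Delta u$. Since $R=\e\Delta u+\Le u$, Young's inequality gives the first bound in \eqref{eq:energy}. Expanding $(R-\e\Delta u)^2$ gives the second.

For $w=\frac12|p-v|$, the relation $q_x=p_y$ yields
\begin{align*}
w_t+(qw)_x+vw_y=\tfrac12\sgn(p-v)\,(p_t+qp_x+pp_y)=\tfrac12\sgn(p-v)\,R_x .
\end{align*}
Multiplying by $\phi$ and integrating by parts gives \eqref{eq:balance}.

Let $\alpha=\phi_1(z,p)$, $\beta=\phi_2(z,q)$ and $Q=\alpha u_{xx}+\beta u_{yy}$. By \eqref{eq:energy} and \eqref{eq:balance}, the left-hand side of \eqref{eq:sharp} is $-\int QR+O(\sqrt\e)$. We have
\begin{align*}
-QR\leq\frac{(\Le u)^2}{4\e}+\e\,Q(Q-\Delta u).
\end{align*}
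With $k=\alpha(1-\beta)+\beta(1-\alpha)\geq0$,
\begin{align*}
Q(Q-\Delta u)=-\alpha(1-\alpha)u_{xx}^2-\beta(1-\beta)u_{yy}^2-k\,u_{xx}u_{yy}\leq-k\det\nabla^2u .
\end{align*}
Let $H(z,p,q)=\int_0^pk(z,p',q)\,dp'$. The spatial Jacobian of $(H(z,\nabla u),u_y)$ has integral zero on $\T^2$. It equals $k\det\nabla^2u+H_xu_{yy}-H_yu_{xy}$, where the partial derivatives $H_x,H_y$ are bounded by $C|p|$. Hence $\e|\int k\det\nabla^2u|\leq C\e\|\nabla u\|_2\|\nabla^2u\|_2\leq C\sqrt\e$.
\end{proof}

The next lemma is a div-curl argument in the manner of Tartar \cite{tartar}. Some care is needed because $|\nabla h_\e|^2$ may concentrate.

\begin{lemma}\label{l:limit}
In the setting of Theorem~\ref{t:main}(i), suppose $\liminf I_\e(h_\e)<\infty$. Then $h$ satisfies the assumptions of Proposition~\ref{p:lower}, with
\begin{align*}
(m_1^++m_2^+)(\Omega\times\R)\leq\liminf_{\e\to0}I_\e(h_\e).
\end{align*}
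\end{lemma}

\begin{proof}
We may assume that $h_\e$ is smooth. We take a subsequence realizing the lower limit, along which $(p_\e,q_\e)=\nabla h_\e$ generates a Young measure $\langle\cdot\rangle$ and $|\nabla h_\e|^2dz\rightharpoonup\Lambda$. Let $R_\e=F(Dh_\e)$. By \eqref{eq:energy}, $R_\e\to0$ in $L^2$ and $R_\e\nabla^2h_\e$ is bounded in $L^1$. So \eqref{eq:balance} on $(0,T)$ gives, along a further subsequence, $K_i(h_\e,\phi)\to\int\phi\,dm_i$ for finite measures $m_i$. The bound on $m_1^++m_2^+$ follows from \eqref{eq:sharp}.

By symmetry it suffices to treat $i=1$. Put $w_\e=\frac12|p_\e-v|$ and
\begin{align*}
W=\tfrac12\langle|p-v|\rangle\geq\tfrac12|h_x-v|,\qquad G=\tfrac12\langle q\,|p-v|\rangle .
\end{align*}
If functions $0\leq\chi_\e\leq1$ tend to $1$ in measure, then along a subsequence
\begin{align}\label{eq:defect}
\chi_\e q_\e w_\e\,dz\rightharpoonup G\,dz+\sigma,\qquad|\sigma|\leq\Lambda .
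\end{align}
The measure $\sigma$ does not depend on $v$, since $q_\e(|p_\e-v|-|p_\e|)$ is bounded in $L^2$. Calling it $\sigma_0$ when $\chi_\e=1$, we get
\begin{align}\label{eq:limkin}
\partial_tW+\partial_x(G+\sigma_0)+v\,\partial_yW=m_1 .
\end{align}
It remains to prove that $F(Dh)=0$, $G=h_yW$ and $\partial_x\sigma_0=0$.

Given $\delta>0$, let $\ell$ be a mollification of a Lipschitz extension of $h$, with $|\ell-h|\leq\delta/2$. Let $\tau$ be smooth, with $\tau(s)=s$ for $|s|\leq\delta$, $|\tau|\leq2\delta$ and $0\leq\tau'\leq1$. We insert $\phi\,\tau(h_\e-\ell)$ in \eqref{eq:balance}. The right-hand side is $O(\delta)+o(1)$, because $|\partial_x\partial_pA|\leq C_\phi(1+|p_\e|)$ for this test function. On the left-hand side the terms with derivatives of $\phi$ are $O(\delta)$, and
\begin{align*}
(\partial_t+q_\e\partial_x+v\partial_y)(h_\e-\ell)=R_\e-(\ell_t+v\ell_y)-q_\e(\ell_x-v).
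\end{align*}
Using \eqref{eq:defect} with $\chi_\e=\tau'(h_\e-\ell)$, we obtain a measure $\sigma_\delta$ with $|\sigma_\delta|\leq\Lambda$ and
\begin{align*}
\iint\phi\,\big(W(\ell_t+v\ell_y)+G(\ell_x-v)\big)\,dz\,dv+\iint\phi\,(\ell_x-v)\,d\sigma_\delta\,dv=O(\delta).
\end{align*}
Let $\delta\to0$ along a sequence. The absolutely continuous parts of $\sigma_\delta$ are dominated by that of $\Lambda$, so we may assume that they converge weakly in $L^1$ to a function $k$. The singular parts are dominated by a fixed singular measure. Since $D\ell\to Dh$ boundedly a.e., the absolutely continuous part of the limiting identity is
\begin{align*}
\Theta(z,v):=W(h_t+vh_y)+G(h_x-v)=(v-h_x)\,k(z).
\end{align*}
By continuity in $v$, this holds for a.e.\ $z$ and all $v$. As $|v|\to\infty$ we have $2W=|v-h_x|+o(1)$ and $2G=\sgn(v)(vh_y-\langle pq\rangle)+o(1)$, so
\begin{align*}
2\Theta=|v|\,(h_t+\langle pq\rangle)+o(|v|).
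\end{align*}
As $\Theta$ is affine in $v$, this forces $h_t+\langle pq\rangle=0$ and $k=0$. Hence $\Theta=0$.

At $v=h_x$ we get $W(z,h_x)F(Dh)=0$. If $W(z,h_x)=0$, then $p=h_x$ almost surely under the Young measure, so $\langle pq\rangle=h_xh_y$. In both cases $F(Dh)=0$. Now $\Theta=(v-h_x)(h_yW-G)$, and therefore $G=h_yW$.

Finally, $Y=W-\frac12|h_x-v|\geq0$ is integrable on $\Omega\times\R$, since $\int Y\,dv$ is half the variance of $p$. For $v>L$, equation \eqref{eq:limkin} reads
\begin{align*}
\partial_tY+\partial_x(h_yY)+v\,\partial_yY+\partial_x\sigma_0=m_1 .
\end{align*}
Test it with $\phi(z)j^{-1}\omega(v/j)$, where $\omega\in C_c^\infty(1,2)$ has integral one. Letting $j\to\infty$ gives $\partial_x\sigma_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}, except for \eqref{eq:stab}]
A finite-entropy solution satisfies \eqref{eq:H} and $\Co(h)<\infty$ by Proposition~\ref{p:lower}. Conversely, assume these two conditions. Then $Z$ is Lebesgue negligible, so $h$ is an a.e.\ solution. Let $m_i$ be the distributions defined in the introduction.

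For $a<b$ let $\Co(a,b)$ be the part of $\Co(h)$ coming from times in $(a,b)$. Proposition~\ref{p:upper} on this interval and a diagonal argument give functions $h_\e\to h$ with bounded gradients, $h_\e(a)=h(a)$ and $\limsup I_\e(h_\e)\leq\Co(a,b)$. By \eqref{eq:energy} and weak convergence, for $t\in[a,b]$,
\begin{align}\label{eq:strong}
\limsup_{\e\to0}\tfrac12\|\nabla h_\e(t)-\nabla h(t)\|_2^2\leq\Co(a,b)+E(h(a))-E(h(t)).
\end{align}
In particular $t\mapsto\Co(0,t)-E(h(t))$ is nondecreasing, so $E(h(t))$ has bounded variation.

Divide $(0,T)$ into intervals of length $\tau$ and take such a sequence on each of them. By \eqref{eq:strong}, the resulting gradients are asymptotically within $O(\sqrt\tau)$ of $\nabla h$ in $L^2(\Omega)$. Now add the inequalities \eqref{eq:sharp}. The functions $A_{\phi_i}(z,\cdot)$ are convex, and each sequence starts exactly at $h$. So by weak lower semicontinuity the sum of the boundary terms has nonnegative lower limit. Letting $\e\to0$ and then $\tau\to0$, we obtain
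\begin{align}\label{eq:mplus}
\langle m_1,\phi_1\rangle+\langle m_2,\phi_2\rangle\leq\Co(h)\qquad\text{for all }\phi_i\in C_c^\infty(\Omega\times\R;[0,1]).
\end{align}
It follows that $m_i$ is a Radon measure: if $|\phi|\leq1$ and a cut-off $\phi_0$ equals $1$ on $\supp\phi$, apply \eqref{eq:mplus} to $(\phi_0\pm\phi)/2$. Its positive part is finite. Its negative part is finite too, because $m_i$ is supported in $|v|\leq S(h)$ and stays bounded when tested with cut-offs in $t$ increasing to $1$. Thus $h$ is a finite-entropy solution.

By \eqref{eq:mplus} and Proposition~\ref{p:lower}, $\pi(m_1^++m_2^+)=e\,\Ha\lfloor\Jn$. The set $\Jn\subset Z$ is rectifiable by Proposition~\ref{p:rect}. The time reversal of $h$ is also a finite-entropy solution, so $\Je$ is rectifiable and $\pi(m_1^-+m_2^-)=e\,\Ha\lfloor\Je$. Subtracting gives \eqref{eq:conc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
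If the lower limit in (i) is finite, Lemma~\ref{l:limit} and Proposition~\ref{p:lower} give \eqref{eq:H} and $\Co(h)\leq\liminf I_\e(h_\e)$. By the preceding proof, $I(h)=\Co(h)$. Part (ii) follows from Proposition~\ref{p:upper}, a diagonal argument and part (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gamma}]
If $S(h_\e)\leq S$ and the costs are bounded, then $|\partial_th_\e|\leq S^2+|R_\e|$ with $R_\e\to0$ in $L^2$. This gives compactness and shows that all limits are Lipschitz, so Theorem~\ref{t:main}(i) applies. For the recovery sequence, apply Theorem~\ref{t:main}(ii) to $\lambda h(\lambda t,x,y)$ with $\lambda<1$. This function has slopes at most $\lambda S$ and cost at most $\lambda^2I(h)$. Then let $\lambda\to1$.
\end{proof}

\section{Proof of the Lower Bound}\label{s:lower}

This section proves Proposition~\ref{p:lower}. We fix a small constant $c_0=c_0(L)$, whose size is dictated by the proofs of Lemmas~\ref{l:cost} and \ref{l:area}. Let $\theta\in(0,1]$ and $r<1/2$. We call $(z_0,P)$ a \emph{$(\theta,r)$-violation} if $B_r(z_0)\subset\Omega$, $|P|\leq L$, $F(P)\geq\theta$ and
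\begin{align*}
h(z_0+z)\leq h(z_0)+P\cdot z+\kappa r\quad\text{for }|z|<r,\qquad\text{where }\kappa=c_0\theta^2 .
\end{align*}
Every point of $Z_\theta^\wedge$ carries a $(\theta,r)$-violation for all small $r$.

When studying a violation we normalize $z_0=0$ and $h(0)=0$, and write
\begin{align*}
g=h-vx,\qquad\eta=y-vt .
\end{align*}
Since $P\cdot z-vx=F(P)t+(P_1-v)(x-P_2t)+P_2\eta$, we have in $B_r$
\begin{align}\label{eq:past}
g\leq\theta t+C\kappa r\qquad\text{if }t\leq0,\ |v-P_1|\leq\kappa,\ |\eta|\leq\kappa r .
\end{align}

In the rest of this section we assume the hypotheses of Proposition~\ref{p:lower}. Then $Xg=X\eta=0$ a.e., and by mollification
\begin{align}\label{eq:test}
\int\phi\,dm_1=-\iint W_1\,X\phi\,dz\,dv
\end{align}
for all Lipschitz $\phi$ with compact support in $\Omega\times\R$.

\begin{lemma}\label{l:cost}
If $(z_0,P)$ is a $(\theta,r)$-violation, then $\pi m_1^+(B_r(z_0))\geq c\,\theta^6r^2$.
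\end{lemma}

\begin{proof}
Let $s=r/(8L)$. We choose the following functions with values in $[0,1]$.
\begin{itemize}
\item A smooth $\psi$ with $\psi=0$ on $(-\infty,-3\theta s/4]$ and $\psi=1$ on $[-\theta s/2,\infty)$.
\item A smooth $\omega(v,\eta)$, supported in the rectangle $|v-P_1|\leq\kappa$, $|\eta|\leq\kappa r$, and equal to $1$ on the concentric rectangle of half the size.
\item The function $\chi=\chi_0((|x|+Lt)/s)$, where $\chi_0$ is smooth and nonincreasing, $\chi_0=1$ on $(-\infty,1]$ and $\chi_0=0$ on $[2,\infty)$. It satisfies $X\chi\leq0$.
\end{itemize}
Let $\phi=-\frac ts\,\psi(g)\,\omega\,\chi$ for $-s\leq t\leq0$, and $\phi=0$ for other times. By \eqref{eq:past}, $\psi(g)\omega\chi=0$ at $t=-s$ if $c_0$ is small. So $\phi$ is Lipschitz and supported in $B_r\times\R$, and \eqref{eq:test} gives
\begin{align*}
\pi m_1^+(B_r)\geq\frac1s\iint_{\{-s<t<0\}}W_1\,\psi(g)\,\omega\,\chi\,dz\,dv .
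\end{align*}
By \eqref{eq:major}, $|g_t+vg_y|=|h_y|\,|h_x-v|\leq2LW_1$. Fix $(v,\eta)$ in the smaller rectangle, and fix $|x|\leq c\theta s$. As $t$ runs from $-s$ to $0$, we have $\chi=1$, and $g$ goes from a value at most $-3\theta s/4$ to a value at least $-\theta s/4$. The integral of $\psi(g)|g_t+vg_y|$ along this segment is therefore at least $\theta s/4$. Integrating in $(x,\eta,v)$, we find
\begin{align*}
\pi m_1^+(B_r)\geq\frac cs\,(\theta s)(\theta s)(\kappa r)\,\kappa\geq c\,\theta^6r^2 .&\qedhere
\end{align*}
\end{proof}

At a jump point the same idea gives the exact constant.

\begin{lemma}\label{l:density}
At every $z_0\in\Jn$,
\begin{align*}
\liminf_{r\to0}\frac{\pi m_1^+(B_r(z_0))}{\omega_2r^2}\geq\frac{|n_1n_2|\,n_1^2}{6\,|n|},
\end{align*}
where $\omega_2$ is the area of the unit disk.
\end{lemma}

\begin{proof}
By reflection we may assume that the jump is a minimum. We rescale $B_r(z_0)$ to $B_1$, keeping the same notation. This multiplies $m_1$ by $r^{-2}$, and the rescaled $h$ converges uniformly to $\min(P^+\cdot z,P^-\cdot z)$. The plane $\Pi=n^\perp$ is a graph over $(t,y)$, and $\Pi\cap B_1$ projects onto an ellipse $\mathcal E$ of area $\omega_2|n_1|/|n|$.

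For $v$ strictly between $P_1^-$ and $P_1^+$, let $P(v)$ be the point of $[P^-,P^+]$ with $P_1(v)=v$. Put
\begin{align*}
f(v)=F(P(v))>0,\qquad\sigma(z,v)=\frac{P(v)\cdot z-h(z)}{f(v)} .
\end{align*}
Then $X\sigma=1$, so $X$ annihilates $t-\sigma$ and $y-v\sigma$. Also $W_1\geq\frac12f(v)|\sigma_x|$.

Take smooth functions with values in $[0,1]$ as follows: $\omega$ is compactly supported between $P_1^-$ and $P_1^+$, $\Phi$ is compactly supported in $\mathcal E$, and $\tau$ is nonincreasing, with $\tau=1$ on $(-\infty,\delta]$ and $\tau=0$ on $[2\delta,\infty)$. On $B_1\times\R$ set
\begin{align*}
\phi=\omega(v)\,\Phi(t-\sigma,y-v\sigma)\,\tau(\sigma).
\end{align*}
For $v\in\supp\omega$, the function $\sigma$ converges uniformly to a function comparable to $\dist(z,\Pi)$. Choose $\delta$ small and then $r$ small. Then $\phi$ has compact support in $B_1\times\R$. Moreover, if $s\in[\delta,2\delta]$ and $\Phi(t-s,y-vs)\neq0$, then $x\mapsto\sigma(t,x,y,v)$ takes the value $s$ at least twice inside $B_1$, once on each side of $\Pi$. By \eqref{eq:test} and the area formula in $x$,
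\begin{align*}
\int\phi\,dm_1&\geq\frac12\iint\omega f\,\Phi(t-\sigma,y-v\sigma)\,|\tau'(\sigma)|\,|\sigma_x|\,dz\,dv\\
&\geq\int\omega f\,dv\int\Phi\,dt\,dy .
\end{align*}
By \eqref{eq:chord}, $\int f\,dv=|n_1|\,|n_1n_2|/6$. We conclude by letting $\omega$ and $\Phi$ increase to $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
A Radon measure whose upper $2$-density is at least $a$ on a Borel set $B$ dominates $a\Ha\lfloor B$, see \cite[Theorem~2.56]{afp}. So Lemma~\ref{l:cost} and the reflection give \eqref{eq:H}. Lemma~\ref{l:density} and its counterpart for $m_2$ show that $\pi(m_1^++m_2^+)$ has lower density at least $e$ on $\Jn$, which gives the second assertion.
\end{proof}

\section{Proof of the Rectifiability}\label{s:rect}

In this section $h$ is any Lipschitz function satisfying \eqref{eq:H}.

By a classical argument, the points where $D^+h$ or $D^-h$ has two distinct elements lie in a countable union $\Sigma$ of Lipschitz surfaces. Indeed, if $D^+h(z)$ has two elements, there are rational $Q\neq Q'$ and an integer $j$ with
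\begin{align*}
h(z+\xi)-h(z)\leq\min(Q\cdot\xi,Q'\cdot\xi)+\tfrac14|Q-Q'|\,|\xi|\qquad\text{for }|\xi|\leq1/j .
\end{align*}
If $z$ and $z+\xi$ have the same $Q,Q',j$ and $|\xi|\leq1/j$, adding the two inequalities gives $|(Q-Q')\cdot\xi|\leq\frac12|Q-Q'||\xi|$. So these points lie locally on a Lipschitz graph.

The key fact is that a violation forces a definite area of violations on $\Sigma$.

\begin{lemma}\label{l:area}
If $(z_0,P)$ is a $(\theta,r)$-violation, then
\begin{align*}
\Ha\big(\Sigma\cap Z^\wedge_{\theta/4}\cap B_r(z_0)\big)\geq c\,\theta^4r^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\lambda=\theta/(4L)$ and $a=\lambda r/(32L)$. For $|t|,|y|\leq a$ and $|v-P_1|\leq\kappa$, define
\begin{align*}
M(t,y,v)=\max_{|x|\leq r/2}\Big(h(t,x,y)-vx-\frac{\lambda x^2}r\Big).
\end{align*}
The expression in parentheses is at least $-\lambda r/16$ at $x=0$, and at most $-3\lambda r/16+2\kappa r$ at $|x|=r/2$. So for small $c_0$ all maximizers are interior.

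The function $M$ is $L$-Lipschitz in $(t,y)$. If it is differentiable at $(t,y,v)$ and $x$ is a maximizer, then
\begin{align}\label{eq:jet}
Q=\Big(M_t,\,v+\frac{2\lambda x}r,\,M_y\Big)\in D^+h(t,x,y),\qquad F(Q)\geq M_t+vM_y-\frac\theta4 .
\end{align}
Let $\mathcal A$ be the set of points of differentiability where $M_t+vM_y\geq\theta/2$.

Put $s=a/(4L)$, so that $\theta s=\theta^2r/(512L^3)$. Let $|\eta|\leq\kappa r$. By \eqref{eq:past}, $M(-s,\eta-vs,v)\leq-\theta s+C\kappa r$, while $M(0,\eta,v)\geq-L\kappa r$. For small $c_0$, the function $t\mapsto M(t,\eta+vt,v)$ thus increases by at least $3\theta s/4$ on $[-s,0]$. Its derivative is at most $3L^2$, so it is at least $\theta/2$ on a set of length $c\theta s$. Hence $\mathcal A$ has volume at least $c(\theta s)(\kappa r)\kappa$. Since $v$ ranges in an interval of length $2\kappa$, the set of $(t,y)$ whose section of $\mathcal A$ has positive length has area at least $c\theta^4r^2$.

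Because $\Ha(Z_{\theta/4})<\infty$, for a.e.\ $(t,y)$ the line $\{(t,x,y)\colon x\in\T\}$ meets $Z_{\theta/4}$ in finitely many points. By \eqref{eq:jet}, the maximizers for all $v$ in the section of $\mathcal A$ are among these points. If the section has positive length, two different values of $v$ must therefore share a maximizer $x$. They give two different elements of $D^+h(t,x,y)$, so $(t,x,y)\in\Sigma\cap Z^\wedge_{\theta/4}$. The lemma follows, since projections do not increase $\Ha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rect}]
A Borel set of finite $\Ha$ measure has density zero at $\Ha$-a.e.\ point of its complement. By Lemma~\ref{l:area} and the reflection, $\Sigma\cap Z_{\theta/4}$ has positive lower density at every point of $Z_\theta$. Hence $\Ha(Z\setminus\Sigma)=0$, and up to a null set $Z$ is covered by countably many $C^1$ surfaces.

Let $\Gamma$ be a $C^1$ surface. At $\Ha$-a.e.\ $z\in Z\cap\Gamma$, the restriction $h|_\Gamma$ is differentiable and all the sets $Z_{1/j}\setminus\Gamma$ have density zero. Fix such a point. Let $\Pi$ be the tangent plane and $\nu$ a unit normal. By reflection we may assume that there is $P\in D^+h(z)$ with $F(P)>0$. Let $u$ be any locally uniform limit of $(h(z+r_k\xi)-h(z))/r_k$ with $r_k\to0$. Then $u\leq P\cdot\xi$, with equality on $\Pi$.

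We claim that $u$ is a viscosity solution in $\R^3\setminus\Pi$. Suppose that $Q\in D^+u(\xi_0)$ with $\xi_0\notin\Pi$ and $F(Q)\geq\theta>0$. For a small fixed $\rho$ and large $k$, the pair $(z+r_k\xi_0,Q)$ is a $(\theta,r_k\rho)$-violation, and its ball does not meet $\Gamma$. Lemma~\ref{l:area} then contradicts the zero density of $Z_{\theta/4}\setminus\Gamma$. The other inequality follows by reflection.

Now define the Lipschitz functions
\begin{align*}
\overline k(\zeta)=\sup_{\xi\cdot\nu=\zeta}\big(u(\xi)-P\cdot\xi\big),\qquad\underline k(\zeta)=\inf_{\xi\cdot\nu=\zeta}\big(u(\xi)-P\cdot\xi\big).
\end{align*}
They are nonpositive and vanish at $0$. Let $f(s)=F(P+s\nu)$. This is a polynomial of degree at most two, with $f(0)>0$ and quadratic coefficient $\nu_1\nu_2$. Suprema of subsolutions are subsolutions, and infima of supersolutions are supersolutions. Applying this to translates of $u$ along $\Pi$, we get
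\begin{align*}
f(\overline k')\leq0\leq f(\underline k')\qquad\text{on }\R\setminus\{0\},
\end{align*}
in the viscosity sense and hence a.e.

For small $\delta>0$ we have $f(\delta)>0$, so $\overline k(\zeta)-\delta\zeta$ has no local maximum in $(0,\infty)$. As it tends to $-\infty$, it is nonincreasing there. Thus $\overline k'\leq0$ on $(0,\infty)$, and likewise $\overline k'\geq0$ on $(-\infty,0)$. It follows that $f$ has roots $s_-<0<s_+$. So $f$ is a concave parabola, and $\nu_1\nu_2<0$.

Consequently $\overline k'\leq s_-\leq\underline k'$ a.e.\ on $(0,\infty)$, and $\overline k'\geq s_+\geq\underline k'$ a.e.\ on $(-\infty,0)$. Since $\underline k\leq\overline k$, both functions equal $\min(s_-\zeta,s_+\zeta)$. Therefore
\begin{align*}
u(\xi)=\min(P^+\cdot\xi,P^-\cdot\xi),\qquad P^\pm=P+s_\pm\nu .
\end{align*}
This does not depend on the sequence $r_k$. Hence $z\in\Jn$, and $n$ is parallel to $\nu$.
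\end{proof}

\section{Proof of the Upper Bound}\label{s:upper}

Fix $0<\theta<\min(1,T/4)$. Choose a smooth function $\lambda$ on $[0,T]$ with
\begin{align*}
\lambda(0)=0,\quad\lambda(T)\leq C\theta,\quad\lambda'\geq\theta,\quad\lambda'\geq3L^2\text{ outside }(\theta,T-\theta).
\end{align*}
We call $w\in C(\overline\Omega)$ \emph{admissible} if it is $C^1$ in time and $C^2$ in space for $t>0$, if $w(0)\geq h(0)$, and if $\Le w\geq0$ on $\{w<h-\theta\}$. We write $\tilde w=w+\lambda(t)$. The first lemma says that an admissible function can fall below $h$ only near a violation.

\begin{lemma}\label{l:contact}
Let $\rho\leq\theta/(4L^2)$ and $\e\leq\theta\rho/4$. Suppose that $w$ is admissible and $\tilde w<h-2\theta$ somewhere. Then there is a $(\theta/2,c_0\theta^2\rho/4)$-violation $(z,P)$ with $P\in D^+h(z)$, such that $z'=z-\rho P$ has time coordinate in $(\theta,T-\theta)$ and, for all $\xi$,
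\begin{align}
&\tilde w(\xi)\geq\tilde w(z')+P\cdot(\xi-z')-\frac{|\xi-z'|^2}{2\rho},\label{eq:c1}\\
&(\tilde w-h)(\xi)\geq(\tilde w-h)(z')-L^2\rho,\qquad(\tilde w-h)(z')\leq-\tfrac32\theta .\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
Maximize $h(z)-\tilde w(z')-|z-z'|^2/(2\rho)$ over $z,z'\in[0,T]\times\R^2$, and set $P=(z-z')/\rho$. Moving $z$ towards $z'$ shows that $|P|\leq L$. So the maximum is at most $(h-\tilde w)(z')+L^2\rho$. It is also at least $\max(h-\tilde w)>2\theta$. This gives \eqref{eq:c2}, and shows that the time $t'$ of $z'$ is positive.

Varying $z'$ gives \eqref{eq:c1}. Hence $\tilde w_t\leq P_0$, $\nabla w=(P_1,P_2)$ and $\Delta w\geq-2/\rho$ at $z'$. Admissibility yields
\begin{align*}
F(P)\geq\lambda'(t')-2\e/\rho\geq\lambda'(t')-\theta/2 .
\end{align*}
Since $F(P)\leq2L^2$, we conclude that $\theta<t'<T-\theta$ and $F(P)\geq\theta/2$. Finally, varying $z$ gives $h(z+\xi)\leq h(z)+P\cdot\xi+|\xi|^2/(2\rho)$, so $(z,P)$ is a violation at the stated scale.
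\end{proof}

\begin{proof}[Proof of \eqref{eq:stab}]
Let $w$ solve $\Le w=0$ with $w(0)=h(0)$, and take $\rho=\theta/(4L^2)$. If $\tilde w<h-2\theta$ somewhere, Lemmas~\ref{l:contact} and \ref{l:cost} give
\begin{align*}
I(h)\geq m_1^+(\Omega\times\R)\geq c\,\theta^{12}.
\end{align*}
So $I(h)<c\theta^{12}$ implies $w\geq h-C\theta$ for all small $\e$, and by reflection $w\leq h+C\theta$. As $\e\to0$, $w$ converges uniformly to $\bar h$. This proves \eqref{eq:stab} when $I(h)$ is small. Otherwise it follows from $\|h-\bar h\|_\infty\leq C$.
\end{proof}

From now on $h$ satisfies the hypotheses of Proposition~\ref{p:upper}, and $S=S(h)$. We let $\alpha=c_1\theta$, where $c_1=c_1(L)$ is a small constant to be fixed below.

The control will be assembled from \emph{patches}. In local coordinates, a patch consists of the following data.
\begin{itemize}
\item Vectors $P^\pm$ with $F(P^\pm)=0$ and $|P^\pm_1|,|P^\pm_2|\leq S$, such that $n=P^+-P^-$ has $n_1n_2<0$.
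\item A function $d(\xi)=n\cdot\xi-f(\xi)$, where $f$ is $C^1$, constant in the direction $n$, and $|Df|\leq\alpha$.
\item A cut-off $\chi\in C_c^\infty(\Omega;[0,1])$.
\end{itemize}
Let $d^\e$ be the mollification of $d$ at scale $\sqrt\e$. Put $\bar P=(P^++P^-)/2$ and $b=|n_1n_2|/(n_1^2+n_2^2)$. The \emph{barrier} and the \emph{source} of the patch are
\begin{align*}
\psi_\e=\bar P\cdot\xi-\frac\e b\log\cosh\frac{b\,d^\e}{2\e},\qquad
\mathcal V_\e=\chi\,\frac{|n_1n_2|}2\cosh^{-2}\frac{b\,d^\e}{2\e}.
\end{align*}
For $f=0$ this is the usual reversed viscous shock profile. As $\e\to0$, $\psi_\e$ converges uniformly to $\psi_0=\bar P\cdot\xi-|d|/2$.

With $k=-\frac12\tanh(bd^\e/(2\e))$ we have $D\psi_\e=\bar P+k\,Dd^\e$, which lies within $\alpha$ of $[P^-,P^+]$. By \eqref{eq:chord} and the choice of $b$, each of $F(D\psi_\e)$ and $-\e\Delta\psi_\e$ equals $|n_1n_2|(\frac14-k^2)$ up to an error $C\alpha+o(1)$. Therefore
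\begin{align}\label{eq:barrier}
\Le\psi_\e\leq\mathcal V_\e+C\alpha+o(1)\qquad\text{on }\{\chi=1\}.
\end{align}
Integrating along lines parallel to $n$, and using $\int_\R\cosh^{-4}=4/3$, we find
\begin{align}\label{eq:patchcost}
\limsup_{\e\to0}\frac1{4\e}\int\mathcal V_\e^2\leq e\,\Ha(\{d=0\}\cap\supp\chi),
\end{align}
where $e\leq C$ is the jump density associated with $n$.

\begin{lemma}\label{l:wedge}
If $P\in D^+h(z)$ and $F(P)>0$, then $P\in[P^-,P^+]$ for some vectors $P^\pm$ as in the definition of a patch.
\end{lemma}

\begin{proof}
The vector $P$ lies in the closed convex hull of the essential range of $Dh$. From $(S\mp h_x)(S\mp h_y)\geq0$ we get $h_t\leq S^2\mp S(h_x+h_y)$ a.e. These affine inequalities pass to $P$, so $F(P)\leq(S\mp P_1)(S\mp P_2)$ for both signs.

The point $(P_1+s,P_2-s)$ lies in $[-S,S]^2$ for $s$ in an interval $[-a_-,a_+]$, and $a_-a_+$ is one of these two products. So there are $s_-<0<s_+$ in this interval with $-s_-s_+=F(P)$. For $\nu=(P_1-P_2+s_-+s_+,1,-1)$ we have $F(P+s\nu)=-(s-s_-)(s-s_+)$. Take $P^\pm=P+s_\pm\nu$.
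\end{proof}

The next lemma is the main step. Let $\Jn^\wedge$ be the set of non-entropic jumps that are minima.

\begin{lemma}\label{l:source}
There are Lipschitz functions $V_\e\geq0$, supported in a fixed compact subset of $\Omega$, with $V_\e+\e|DV_\e|$ bounded uniformly in $\e$ and
\begin{align}\label{eq:Vcost}
\limsup_{\e\to0}\frac1{4\e}\int V_\e^2\leq\int_{\Jn^\wedge}e\,d\Ha+\theta,
\end{align}
such that the following holds for small $\e$. If $w$ is admissible and
\begin{align}\label{eq:pushed}
\Le w\geq V_\e\qquad\text{wherever }w<h-\theta\text{ and }|w_x|,|w_y|\leq S+\theta,
\end{align}
then $\tilde w\geq h-2\theta$ everywhere.
\end{lemma}

\begin{proof}
The parameters $\iota$, $\rho$ and $\e$ will be chosen small, in this order.

\emph{Step 1: patches along most of the jump set.} Let $Z'=Z^\wedge_{\theta/8}$, a set of finite measure. We use Proposition~\ref{p:rect}, the theorems of Egorov and Lusin, and a subdivision into small pieces. This gives finitely many disjoint compact sets $K_i\subset Z'\cap\Jn^\wedge$, whose union $K$ satisfies $\Ha(Z'\setminus K)\leq\iota$, together with $r_0>0$ and patches $(P_i^\pm,d_i,\chi_i)$ such that
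\begin{align}
&d_i=0\text{ on }K_i,\qquad\chi_i=1\text{ near }K_i,\nonumber\\
&|h(z+\xi)-h(z)-\min(P_i^+\cdot\xi,P_i^-\cdot\xi)|\leq\alpha|\xi|\quad\text{for }z\in K_i,\ |\xi|\leq r_0,\label{eq:egorov}\\
&\sum_ie_i\,\Ha(\{d_i=0\}\cap\supp\chi_i)\leq\int_{\Jn^\wedge}e\,d\Ha+\frac\theta2 .\nonumber
\end{align}
Here $P_i^\pm$ are the values of $P^\pm$ at one point of $K_i$. The set $\{d_i=0\}$ is a $C^1$ surface containing $K_i$, written as a graph over $n_i^\perp$.

\emph{Step 2: patches at the remaining violations.} Let $\mathcal P$ be the set of $(\theta/2,c_0\theta^2\rho/4)$-violations $(z,P)$ such that $P\in D^+h(z)$, the time of $z-\rho P$ lies in $(\theta,T-\theta)$, and $\dist(z,K)>\rho$. By Lemma~\ref{l:area}, each of them satisfies
\begin{align*}
\Ha\big((Z'\setminus K)\cap B_\rho(z)\big)\geq c(\theta)\rho^2 .
\end{align*}
So these points $z$ are covered by at most $C(\theta)\iota\rho^{-2}$ balls of radius $2\rho$. Hence we can select at most $C(\theta)\iota\rho^{-2}$ pairs $(z_j,P_j)\in\mathcal P$ such that every $(z,P)\in\mathcal P$ satisfies
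\begin{align}\label{eq:net}
|z-z_j|\leq\alpha^2\rho,\qquad|P-P_j|\leq\alpha^2\qquad\text{for some }j .
\end{align}
To each $j$ we attach a patch. Its vectors $P_j^\pm$ are given by Lemma~\ref{l:wedge}. With $z_j'=z_j-\rho P_j$, we take $d_j=n_j\cdot(\xi-z_j')$, and $\chi_j$ equal to $1$ on $B_{3\alpha\rho}(z_j')$ and supported in $B_{4\alpha\rho}(z_j')$. By \eqref{eq:patchcost}, these patches cost at most $C(\theta)\iota$ in total, whatever $\rho$ is. We fix $\iota$ so that this is at most $\theta/2$.

Let $V_\e$ be the maximum of the sources of all the patches. It has the stated bounds and satisfies \eqref{eq:Vcost}.

\emph{Step 3: choice of a barrier.} Suppose that $\tilde w<h-2\theta$ somewhere, and take $z,z',P$ from Lemma~\ref{l:contact}. We claim that for some patch and some $R\in\{\rho/\alpha,\alpha\rho\}$ we have $\chi=1$ on $B_R(z')$ and
\begin{align}\label{eq:claim}
\tilde w-\psi_0\geq(\tilde w-\psi_0)(z')-C_1\alpha R\qquad\text{on }\overline{B_R(z')},
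\end{align}
where $C_1$ depends only on $L$.

If $\dist(z,K_i)\leq\rho$ for some $i$, use the patch $i$ and $R=\rho/\alpha$. For small $\rho$, \eqref{eq:egorov} and $|Dd_i-n_i|\leq\alpha$ show that $h-\psi_0$ oscillates by at most $C\alpha R$ on $B_R(z')$. Since $\rho=\alpha R$, the claim follows from \eqref{eq:c2}.

Otherwise $(z,P)\in\mathcal P$. Use the patch $j$ given by \eqref{eq:net}, and $R=\alpha\rho$. Then $|z'-z_j'|\leq2\alpha R$. Since $P_j\in[P_j^-,P_j^+]$, we have $\psi_0(\xi)-\psi_0(z_j')\leq P_j\cdot(\xi-z_j')$. Hence
\begin{align*}
\psi_0(\xi)-\psi_0(z')\leq P\cdot(\xi-z')+C\alpha R\qquad\text{on }\overline{B_R(z')}.
\end{align*}
Since $R^2/\rho=\alpha R$, the claim follows from \eqref{eq:c1}.

\emph{Step 4: contradiction.} There are finitely many patches, so the following smallness conditions on $\e$ do not depend on $w$. By \eqref{eq:claim}, for small $\e$ the minimum of
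\begin{align*}
\tilde w(\xi)-\psi_\e(\xi)+(C_1+1)\,\alpha\,\frac{|\xi-z'|^2}R
\end{align*}
over $\overline{B_R(z')}$ is attained at an interior point $\xi_0$. At this point,
\begin{align*}
\tilde w\leq\tilde w(z')+CR,\qquad|D\tilde w-D\psi_\e|\leq C\alpha,\qquad\Delta w\geq\Delta\psi_\e-C/R .
\end{align*}
By \eqref{eq:c2}, $w(\xi_0)<h(\xi_0)-\theta$ if $\rho$ is small. Also $|w_x|,|w_y|\leq S+C\alpha\leq S+\theta$ at $\xi_0$ if $c_1$ is small. So \eqref{eq:pushed} and \eqref{eq:barrier} give, at $\xi_0$,
\begin{align*}
V_\e+\theta\leq\Le\tilde w\leq\Le\psi_\e+C\alpha+C\e/R\leq V_\e+C\alpha+o(1).
\end{align*}
Here $C$ depends only on $L$. We fix $c_1$ so that $C\alpha\leq\theta/2$, and reach a contradiction for small $\e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Let $V_\e^\wedge$ be given by Lemma~\ref{l:source}. Let $V_\e^\vee\geq0$ be obtained by applying the lemma to $-h(t,x,-y)$ and changing $y$ back to $-y$. Let $\beta(s)=\min(s_+/\theta,1)$. Let $\vartheta\colon\R^2\to[0,1]$ be smooth, equal to $1$ on $[-S-\theta,S+\theta]^2$ and supported in $(-S-2\theta,S+2\theta)^2$. We define $h_\e$ by $h_\e(0)=h(0)$ and
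\begin{align}\label{eq:feedback}
\Le h_\e=\big(V_\e^\wedge\,\beta(h-h_\e)-V_\e^\vee\,\beta(h_\e-h)\big)\,\vartheta(\nabla h_\e).
\end{align}

To solve this, first truncate the nonlinearity $h_xh_y$ outside the square $[-S-2\theta,S+2\theta]^2$. The result is a semilinear heat equation with a bounded Lipschitz nonlinearity. It has a global solution in $\X\cap C(\overline\Omega)$, which is classical for $t>0$ \cite{lsu}. Suppose that for some $\delta>0$ the function
\begin{align*}
h_\e(t,x,y)-h_\e(t,x',y)-(S+2\theta)|x-x'|-\delta t
\end{align*}
has a positive maximum. There $t>0$ and $x\neq x'$. The gradients at the two points coincide, and $\vartheta$ vanishes at them. The difference of the Laplacians is nonpositive, and that of the time derivatives is at least $\delta$. This contradicts the equation. The same argument applies in $y$. So $S(h_\e)\leq S+2\theta$, and the truncation is inactive.

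The function $h_\e$ is admissible and satisfies \eqref{eq:pushed}, so $h_\e\geq h-C\theta$. By reflection $h_\e\leq h+C\theta$. Since $|\Le h_\e|\leq\max(V_\e^\wedge,V_\e^\vee)$, the bound on $I_\e(h_\e)$ follows from \eqref{eq:Vcost}.

Finally, $\nabla h_\e$ and $(\partial_t-\e\Delta)h_\e$ are bounded uniformly in $\e$. Interior estimates for the heat equation, applied to $\e^{-1}h_\e(\e z)$, give $\|\nabla h_\e(t)\|_{C^{1/2}}=O(\e^{-1/2})$ for $t\geq\e$. The right-hand side of \eqref{eq:feedback} vanishes for $t\leq\e$ when $\e$ is small, so it obeys the same bound at all times.
\end{proof}

\section{Proof of Theorem \ref{t:ldp}}\label{s:ldp}

Let $\zeta$ solve $d\zeta=\e\Delta\zeta\,dt+\sqrt{2\e\gamma}\,dB^N$ with $\zeta(0)=0$. It is a continuous linear function of the path $B^N$. Let $U\in L^2(\Omega)$ have degree at most $N$ in each space variable. The solution of \eqref{eq:spde} driven by the shifted path $B^N+(2\e\gamma)^{-1/2}\int_0^tU$ is $u+\zeta$, where
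\begin{align}\label{eq:shifted}
\Le u=U-u_x\zeta_y-u_y\zeta_x-\zeta_x\zeta_y,\qquad u(0)=h_0 .
\end{align}
The maximum principle for the differentiated equation and Gronwall's lemma bound $\nabla u$. So \eqref{eq:shifted} has a unique global solution $u\in\X$ with bounded gradient. The squared Cameron--Martin norm of the shift is $\|U\|_2^2/(2\e\gamma)$.

Each Fourier coefficient of $\zeta$ is bounded on $[0,T]$ by $2\sqrt{2\e\gamma}$ times the supremum of the modulus of a Brownian motion. Hence $\mathbb E\|\zeta\|_\infty\leq C\sqrt{\e\gamma}\,N^2\to0$. At each point, $\nabla\zeta$ is Gaussian with variance at most $C\gamma N^2$. The supremum of a trigonometric polynomial of degree $N$ is controlled by its values on a grid of $CN^2$ points, so
\begin{align*}
\mathbb E\|\nabla\zeta(t)\|_\infty^4\leq C(\gamma N^2\log N)^2=o(\e^2).
\end{align*}
Thus there is $\delta_\e\to0$ such that the symmetric set of paths
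\begin{align*}
\mathcal G_\e=\big\{\|\zeta\|_\infty+\e^{-1/2}\|\nabla\zeta\|_{L^4_tL^\infty}\leq\delta_\e\big\}
\end{align*}
has probability at least $1/2$.

\begin{proof}[Proof of the upper bound]
We may assume $I(h)>0$. Let $0<a<I(h)$. Consider a path in $\mathcal G_\e$ and a shift with $\|U\|_2^2\leq4\e a$. By \eqref{eq:shifted} and \eqref{eq:energy},
\begin{align*}
I_\e(u)^{1/2}\leq\sqrt a+C\delta_\e\big(1+\sup_t\|\nabla u(t)\|_2\big)\leq\sqrt a+C\delta_\e\big(1+I_\e(u)^{1/2}\big).
\end{align*}
So $I_\e(u)\leq a+o(1)$, uniformly in the path and the shift. By Theorem~\ref{t:main}(i), there is $\delta>0$ such that, for small $\e$, all these functions satisfy $\|u+\zeta-h\|_2\geq\delta$.

The event $\{\|h^\e-h\|_2<\delta\}$ is therefore disjoint from the enlargement of $\mathcal G_\e$ by the Cameron--Martin ball of radius $r=\sqrt{2a/\gamma}$. By Borell's inequality \cite{borell}, the complement of the $r$-enlargement of a set of Gaussian measure at least $1/2$ has measure at most $e^{-r^2/2}$. Hence
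\begin{align*}
\mathbb P(\|h^\e-h\|_2<\delta)\leq e^{-a/\gamma}.&\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of the lower bound]
We may assume $I(h)<\infty$. Given $\delta>0$, take $h_\e$ from Proposition~\ref{p:upper} with $C\theta\leq\delta/2$. Let $U$ be the spatial Fej\'er mean of order $N$ of $\Le h_\e$. Then
\begin{align*}
\|U\|_2^2\leq4\e I_\e(h_\e),\qquad\|U-\Le h_\e\|_\infty=O\big((\e N)^{-1/2}\big)\to0 .
\end{align*}
For a path in $\mathcal G_\e$, the difference $u-h_\e$ vanishes at $t=0$ and solves a linear drift-diffusion equation with source
\begin{align*}
U-\Le h_\e-\partial_xh_\e\,\zeta_y-\partial_yh_\e\,\zeta_x-\zeta_x\zeta_y .
\end{align*}
Since $\nabla h_\e$ is bounded, this source tends to zero in $L^1_tL^\infty$, uniformly on $\mathcal G_\e$. The maximum principle gives $\|u+\zeta-h\|_\infty<\delta$ for small $\e$. So the event $\{\|h^\e-h\|_\infty<\delta\}$ contains the translate of $\mathcal G_\e$ by the shift. The Cameron--Martin formula and the symmetry of $\mathcal G_\e$ yield
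\begin{align*}
\mathbb P(\|h^\e-h\|_\infty<\delta)\geq\tfrac12\exp\Big(-\frac{\|U\|_2^2}{4\e\gamma}\Big)\geq\tfrac12\exp\Big(-\frac{I_\e(h_\e)}\gamma\Big).
\end{align*}
Since $\gamma\to0$ and $\limsup I_\e(h_\e)\leq I(h)+2\theta$, we conclude by letting $\theta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{afp} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{amt} F.~Ancona, E.~Marconi and L.~Talamini, On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with $\gamma=3$, arXiv:2601.03739.

\bibitem{bbc} J.~Barr\'e, C.~Bernardin and R.~Chetrite, Density large deviations for multidimensional stochastic hyperbolic conservation laws, \emph{J. Stat. Phys.} 170 (2018).

\bibitem{bbmn} G.~Bellettini, L.~Bertini, M.~Mariani and M.~Novaga, $\Gamma$-entropy cost for scalar conservation laws, \emph{Arch. Ration. Mech. Anal.} 195 (2010).

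\bibitem{borell} C.~Borell, The Brunn--Minkowski inequality in Gauss space, \emph{Invent. Math.} 30 (1975).

\bibitem{bt} A.~Borodin and F.~Toninelli, Two-dimensional anisotropic KPZ growth and limit shapes, arXiv:1806.10467.

\bibitem{ces} G.~Cannizzaro, D.~Erhard and P.~Sch\"onbauer, 2D anisotropic KPZ at stationarity: scaling, tightness and non triviality, arXiv:1907.01530.

\bibitem{cet} G.~Cannizzaro, D.~Erhard and F.~Toninelli, The stationary AKPZ equation: logarithmic superdiffusivity, arXiv:2007.12203.

\bibitem{clm} A.~A.~Contreras Hip, X.~Lamy and E.~Marconi, Generalized characteristics for finite entropy solutions of Burgers' equation, arXiv:2109.08683.

\bibitem{cil} M.~G.~Crandall, H.~Ishii and P.-L.~Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{dow} C.~De Lellis, F.~Otto and M.~Westdickenberg, Structure of entropy solutions for multi-dimensional scalar conservation laws, \emph{Arch. Ration. Mech. Anal.} 170 (2003).

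\bibitem{jensen} L.~Jensen, \emph{Large deviations of the asymmetric simple exclusion process in one dimension}, PhD thesis, New York University, 2000.

\bibitem{lsu} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva, \emph{Linear and quasi-linear equations of parabolic type}, American Mathematical Society, 1968.

\bibitem{lo} X.~Lamy and F.~Otto, On the regularity of weak solutions to Burgers equation with finite entropy production, arXiv:1704.07633.

\bibitem{lt} M.~Legras and F.~Toninelli, Hydrodynamic limit and viscosity solutions for a 2D growth process in the anisotropic KPZ class, arXiv:1704.06581.

\bibitem{marconi} E.~Marconi, The rectifiability of the entropy defect measure for Burgers equation, arXiv:2004.09932.

\bibitem{mariani} M.~Mariani, Large deviations principles for stochastic scalar conservation laws, \emph{Probab. Theory Related Fields} 147 (2010).

\bibitem{qt} J.~Quastel and L.-C.~Tsai, Hydrodynamic large deviations of TASEP, arXiv:2104.04444.

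\bibitem{tww} Z.~Tan, Y.~Wang and Y.~Wu, Concentration of entropy productions for the planar eikonal equation, arXiv:2612.40268.

\bibitem{tartar} L.~Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear analysis and mechanics: Heriot-Watt Symposium IV}, Pitman, 1979.

\bibitem{varadhan} S.~R.~S.~Varadhan, Large deviations for the asymmetric simple exclusion process, in \emph{Stochastic analysis on large scale interacting systems}, Adv. Stud. Pure Math. 39, 2004.

\bibitem{wolf} D.~E.~Wolf, Kinetic roughening of vicinal surfaces, \emph{Phys. Rev. Lett.} 67 (1991).

\end{thebibliography}

\end{document}
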